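\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{{\cal S}}
\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\E}{{\cal E}}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Av}{{\rm Av}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\title{Spectra of the Lichnerowicz Laplacian on Einstein manifolds of arbitrarily small diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\parindent=0cm\parskip=4pt
\begin{document}
\maketitle

{\bf Abstract.} We construct compact simply connected Einstein manifolds with $\Ric=(n-1)g$ and arbitrarily small diameter, for $n=6,7,8$ and for every $n\geq18$. Their first eigenvalue is arbitrarily large, which disproves the geometric form of a conjecture of Collins, Jafferis, Vafa, Xu and Yau. In dimension six we also determine the part of the Lichnerowicz spectrum on symmetric $2$-tensors which remains bounded.

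\section{Introduction}

Let $(M,g)$ be a Riemannian $n$-manifold, $D$ its Levi-Civita connection and $\s^p(M)$ its space of symmetric covariant $p$-tensor fields. We write $\de$ for the divergence, and $\de^*\om=L_{\om^\sharp}g$ for a $1$-form $\om$. The Lichnerowicz Laplacian $\De_g$ is the Hodge Laplacian on functions and on $1$-forms. On $\s^2(M)$ it is
\[\De_gh=D^*Dh+\Ric\circ h+h\circ\Ric-2\mathring Rh,\]
where $\mathring R$ is the action of the curvature, with $\mathring Rg=\Ric$. Put $\beta_gh=\de h+\frac12d\,{\rm Tr}\,h$. We shall use the identities (see [3])
\begin{equation}\label{id}
\Ric'_g(h)=\tfrac12\De_gh-\tfrac12\de^*\beta_gh,\qquad \beta_g\Ric=0,\qquad \beta_g\de^*\om=\De_g\om-2\Ric(\om).
\end{equation}
If $g$ is Einstein, $\De_g$ commutes with ${\rm Tr}$ and with $\de$.

Suppose that $M$ is compact and that $\Ric=(n-1)g$. In Kaluza--Klein theory the eigenvalues of $\De_g$ give the masses of the fields, in units of the cosmological constant. On the round sphere they were computed on every $\s^p$ by Boucetta [4]. By the theorem of Lichnerowicz and Obata, the sphere has the smallest possible first eigenvalue $\lambda_1=n$ on functions. It is natural to ask how large $\lambda_1$ can be. Physicists call this the problem of scale separation. Here is what was known.
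\begin{enumerate}
\item One has $\pi^2\leq\lambda_1\,{\rm diam}(M)^2\leq C(n)$ by [19] and [5]. An upper bound for $\lambda_1$ is thus the same as a lower bound for the diameter.
\item The quotients of $S^n$ by finite groups have diameter at least $c(n)>0$ [11].
\item Collins, Jafferis, Vafa, Xu and Yau [7] studied these quotients and Sasaki--Einstein manifolds, and conjectured that such a bound holds for all internal spaces in holography. Its geometric form is that $\Ric=(n-1)g$ implies ${\rm diam}(M)\geq c(n)$.
\item In the opposite direction, Cribiori, Junghans, Van Hemelryck, Van Riet and Wrase [8], following [9], proposed seven-dimensional counterexamples. Their argument is a formal expansion around intersecting singular sources, and does not produce a smooth metric.
\item New infinite families of positive Einstein $4$-manifolds were found recently in [6] and [16]. To our knowledge, no family with diameter tending to zero has been constructed in any fixed dimension.
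\end{enumerate}

We show here that there is no such bound for $n=6,7,8$ and for $n\geq18$, even among simply connected manifolds (Theorem 4.1). For our six-dimensional examples, the nonzero eigenvalues on functions and on $1$-forms all tend to infinity. So do the eigenvalues on $\s^2$, with exactly six exceptions, which converge to $-20,0,0,0,60,160$ (Theorem 5.1).

The construction goes as follows. We start from a bundle of very small $2$-tori, with large Chern classes, over a flat $4$-torus. We divide by a finite group and insert copies of the Atiyah--Hitchin manifold along four disjoint singular sets. This manifold has negative mass, and so it contributes to the mean Ricci curvature with the sign opposite to that of the curvature of the bundle. For a suitable choice of six lengths, the sum of the two contributions is a small positive multiple of the metric, and we can perturb to an Einstein metric. Each further dimension is a circle, which is balanced by a Schwarzschild metric.

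The idea of balancing fluxes against sources of negative tension comes from string theory [8], [9], as does the role of the Atiyah--Hitchin metric [18]. Foscolo [10] glued this metric into circle bundles to obtain Ricci-flat metrics on the K3 surface. Half-translations were used to separate fixed sets by Joyce [14], and Schwarzschild metrics were inserted in tori by Anderson [1]. What is new is a configuration in which the sources are disjoint and their charges cancel, together with the proof that it yields exact solutions.

\section{The kernel of $\De$ on two Ricci-flat manifolds}

Let $Q\to\R^3\setminus\{0\}$ be the unit circle bundle of the pull-back of $(TS^2)^{\otimes2}$. Let $\theta_0$ be its standard connection form, with period $2\pi$, and let $\si$ be the involution induced by $x\mapsto-x$.

The Atiyah--Hitchin manifold $\A$ is the moduli space of centred $2$-monopoles [2]. It is a complete hyperk\"ahler $4$-manifold with $\pi_1(\A)=\Z_2$. Its end is that of $Q/\si$. After scaling by $\ep$, its metric is, with all derivatives,
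\begin{equation}\label{ah}
\Bigl(1-\frac{2\ep}r\Bigr)|dx|^2+\Bigl(1-\frac{2\ep}r\Bigr)^{-1}\ep^2\theta_0^2+O(e^{-cr/\ep}),\qquad r=|x|
\end{equation}
(see also [10]). There is no nonzero $L^2$ harmonic $2$-form on $\A$: on its double cover these forms are the multiples of Sen's form, which is odd [12], [13].

The Schwarzschild manifold $\B=\R^2\times S^3$ has the complete Ricci-flat metric
\[V\,dy^2+V^{-1}ds^2+s^2g_{S^3},\qquad V=1-s^{-2},\quad s\geq1,\quad y\in\R/2\pi\Z.\]
The group $O(2)$ acts on $y$. After scaling by $m$ and putting $ms=r+m^2/4r$, the metric on the end, which is that of $\R^4\times S^1$, becomes
\begin{equation}\label{sch}
\Bigl(1+\frac{m^2}{2r^2}\Bigr)|dx|^2+\Bigl(1-\frac{m^2}{r^2}\Bigr)m^2dy^2+O(m^4r^{-4}).
\end{equation}

In this section $\ep=m=1$. Put $d=3$ for $\A$ and $d=4$ for $\B$. On both ends the curvature is $O(r^{-d})$, and $\De r^{-b}=(b(d-2-b)+o(1))r^{-b-2}$. This has the following consequence.

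$(*)$ {\it If $w\geq0$ satisfies $\De w\leq Cr^{-3}w$ weakly on the end and $w=O(r^{-a})$ for some $a>0$, then $w=O(r^{-b})$ for every $b<d-2$.}

Indeed, take $0<b'<\min(a,d-2)$. For large $r$, both $r^{-b}$ and $r^{-b'}$ are supersolutions. The maximum principle gives $w\leq C'r^{-b}+t\,r^{-b'}$ for every $t>0$.

\begin{Le} Let $u$ be a $1$-form or a symmetric $2$-tensor on $\A\times\R^k$ with $\De u=\mu u$, $\mu\leq0$ and $|u|\leq C(1+r)^{-1/4}$. Then $u=0$.\end{Le}

{\bf Proof.} Split $u$, by means of a parallel frame of $\R^k$, into functions, $1$-forms and trace-free symmetric $2$-tensors on $\A$, depending on a point of $\R^k$. The operator $\De$ preserves this splitting.

On the first two types $\De=D^*D$, so the norm of such a component is subharmonic. After translating in $\R^k$ and passing to a limit, the norm attains its supremum. It is then constant, hence zero.

Orient $\A$ so that $\Lambda^+$ has a parallel frame. The trace-free symmetric tensors form the bundle $\Lambda^+\otimes\Lambda^-$, and $\De$ commutes with parallel bundle maps. So we are reduced to an anti-self-dual form $\alpha$ on $\A$, depending on a point of $\R^k$, with $\De\alpha=\mu\alpha$. Its codifferential along $\A$ is a decaying solution of the same equation, so it vanishes by the previous case. Thus $\alpha$ is closed and coclosed on each slice.

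Such forms satisfy $|D\alpha|^2\geq\frac32|d|\alpha||^2$ [17]. The Bochner formula then gives $\De|\alpha|^{1/2}\leq C|{\rm Rm}|\,|\alpha|^{1/2}$ on the slice. By $(*)$, $|\alpha|=O(r^{-7/4})$. Since $\A$ has cubic volume growth, $\alpha$ is in $L^2$, and so $\alpha=0$. Q.E.D.

The next lemma is a form of the linearized uniqueness of static black holes. The reduction used in its proof is that of [15].

\begin{Le} Let $u\in\s^2(\B)$ be invariant under $O(2)$ and under the antipodal map of $S^3$. If $\De u=0$ and $u=O(s^{-1/4})$, then $u=0$.\end{Le}

{\bf Proof.} The maximum principle gives ${\rm Tr}\,u=0$ and $\de u=0$, so that $\Ric'(u)=0$. By $(*)$ and elliptic estimates, $D^ju=O(s^{-3/2-j})$. We may decompose $u$ under $O(4)$ and treat each component separately. Put $e^0=V^{1/2}dy$ and $e^1=V^{-1/2}ds$. The sectional curvatures are $3s^{-4}$ on the plane of $e^0,e^1$, then $-s^{-4}$ on the mixed planes, and $s^{-4}$ on the planes tangent to $S^3$.

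\begin{enumerate}
\item Suppose that the representation does not occur in $C^\infty(S^3)$. Then the $\R^2$ block of $u$ vanishes, and so $\langle\mathring Ru,u\rangle\leq s^{-4}|u|^2$. Since $\De s^{-2}=4s^{-6}$, we have $\int|d\phi|^2\geq4\int s^{-4}\phi^2$ for compactly supported $\phi$. The decay allows us to take $\phi=|u|$. Hence $0=\int\langle\De u,u\rangle\geq2\int s^{-4}|u|^2$.

\item Suppose that $u=u_0(e^0)^2+u_1(e^1)^2+u_2s^2g_{S^3}$ is $O(4)$-invariant. Then $u_0=-u_1-3u_2$, and the equations $\de u=0$, $\De u=0$ give
\[(s^3Vu_1)'=3(s^2-2)u_2,\qquad s^{-3}(s^3Vu_2')'=2Vs^{-2}(u_2-u_1)-10s^{-4}u_2.\]
Integrating from $s=1$ and using Gronwall's inequality, we see that a regular solution is determined by $u_2(1)$. It is therefore a multiple of
\[u_1=-\tfrac14+\tfrac54s^{-2}-\tfrac52s^{-4},\qquad u_2=-\tfrac14+\tfrac54s^{-4},\]
which does not decay.

\item Suppose that $u$ is built from a spherical harmonic $Y$ of degree $l\geq1$. By the antipodal invariance $l$ is even, so $\lambda=l(l+2)\geq8$. Let $b\otimes dY+dY\otimes b$ be the mixed part of $u$, and $c\,({\rm Hess}\,Y)_0$ its trace-free part on $S^3$. Here $b$ is a smooth $1$-form and $c$ a smooth function on $\R^2$. Put
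\[\xi=Y\bigl(b-\tfrac12s^2d(c/s^2)\bigr)+\tfrac12c\,dY.\]
Then $\xi=O(s^{-1/2})$, and
\[u-\de^*\xi=Y\bigl(u_0(e^0)^2+u_1(e^1)^2+u_2s^2g_{S^3}\bigr),\qquad u_i=O(s^{-3/2}).\]
This tensor is annihilated by $\Ric'$. The trace-free part of this equation on $S^3$ reads $u_0+u_1+u_2=0$. With $\Phi=3su_2$ and $W=sV(u_1-u_0)$, the mixed part and the trace on $S^3$ become
\[W'=V\Phi',\qquad s(sW')'=(\lambda-2-2s^{-2})\Phi+3W,\]
and $W(1)=W'(1)=0$.

If $\Phi(1)>0$, then $\Phi$, $W$ and $W'$ are positive for $s>1$, and $s(sW')'\geq3W$. So $W$ is unbounded, contradicting $W=O(s^{-1/2})$. The case $\Phi(1)<0$ is the same. Hence $\Phi(1)=0$, and Gronwall's inequality gives $\Phi=W=0$. Thus $u=\de^*\xi$. By (\ref{id}), $D^*D\xi=0$, and since $\xi$ decays it vanishes. Q.E.D.
\end{enumerate}

\section{A family of almost Einstein metrics}

We first describe the manifolds. On $T^4=\R^4/\Z^4$, with indices taken modulo $4$, consider
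\[\begin{array}{ll}
\si_1(x)=(x_1,-x_2,-x_3,\frac12-x_4),&\si_2(x)=(\frac12-x_1,x_2,-x_3,-x_4),\\[2pt]
\si_3(x)=(-x_1,\frac12-x_2,x_3,-x_4),&\si_4(x)=(-x_1,-x_2,\frac12-x_3,x_4).
\end{array}\]
These involutions commute and generate a group $G\simeq\Z_2^4$. A product of two or three of them translates some coordinate by $\frac12$, and so has no fixed point.

The fixed set $\Sigma_i$ of $\si_i$ consists of eight circles parallel to the $x_i$-axis, which $G/\langle\si_i\rangle$ permutes simply transitively. The product $\iota=\si_1\si_2\si_3\si_4$ has the sixteen fixed points $\{\frac14,\frac34\}^4$, which form two orbits $Z_1,Z_2$ of eight points each. All these sets are disjoint. Put $\Sigma=\bigcup\Sigma_i$.

Let $\bar\imath\in\{1,2\}$ have the parity of $i$. For $a=1,2$, let $\chi_a$ be the character by which $G$ acts on $dx_a\wedge dx_{a+2}$. Thus $\chi_a(\si_i)=-1$ exactly when $\bar\imath=a$. A {\it $\chi_a$-bundle} is a Hermitian line bundle with an action of $G$ which is linear where $\chi_a=1$ and antilinear where $\chi_a=-1$.

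\begin{Le} There are $\chi_a$-bundles $N_a$ over $T^4\setminus\Sigma$ and $E_a$ over $T^4$ with the following properties.
\begin{enumerate}
\item $E_a$ has an invariant connection with curvature form $8\pi\,dx_a\wedge dx_{a+2}$.
\item At each of its fixed points, $\iota$ acts by $-1$ on $N_1$ and trivially on $N_2$ and $E_a^{\otimes2}$.
\item Let $\ell$ be a circle of $\Sigma_i$, $a=\bar\imath$ and $b=3-a$. On a tube around $\ell$, and equivariantly under $\si_i$, the circle bundle of $N_a$ is the pull-back of $Q$ (with one of its two orientations) and $N_b$ is trivial. Along $\ell$, the bundle $E_a^{\otimes2}$ has a parallel $\si_i$-invariant unit section, and $\si_i$ acts trivially on $E_b^{\otimes2}$.
\end{enumerate}\end{Le}

{\bf Proof.} Let $C$ be a closed invariant submanifold of codimension two, with a coorientation which $G$ multiplies by $\chi_a$. It defines a $\chi_a$-bundle: glue the normal bundle of $C$, pulled back to a tubular neighbourhood, to the trivial bundle by the tautological section.

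For $E_a$ take $C=\{x_a,x_{a+2}\in\frac12\Z\}$, cooriented by $dx_a\wedge dx_{a+2}$. This bundle has degree $4$, and averaging gives the connection in 1.

In $T^4\setminus\Sigma_1$ take
\[C=\{x_3\in\tfrac12\Z,\ x_4\in\tfrac14+\tfrac12\Z\}\setminus\Sigma_1,\quad\mbox{cooriented by }\ {\rm sign}(\sin2\pi x_2)\,dx_3\wedge dx_4.\]
The maps $\si_1,\si_3$ reverse this coorientation and $\si_2,\si_4$ preserve it. We get a $\chi_1$-bundle $M_1$, which is independent of $x_1$ and has degree $\pm2$ on the spheres linking $\Sigma_1$. Cyclic permutation of the indices gives $M_2,M_3,M_4$. Put $N_a=(M_a\otimes M_{a+2})^{\otimes2}$, and then multiply the action of $\si_1$ on $N_1$ by $-1$.

A linear involution acts by $\pm1$ on a fixed fibre, hence trivially on its square. This proves 2 and the statements in 3 about $N_b$ and $E_b$. An antilinear involution defines along $\ell$ a real line bundle, whose square is trivial. This applies to $E_a$ and to $M_{i+2}$, which extend across $\ell$. Finally, line bundles on $S^2$ with an antilinear involution over the antipodal map are classified by their twisted Euler class on $\R P^2$, that is, by their degree. So $M_i$ is $TS^2$ or its conjugate on the tube. Changing the sign of an antilinear involution gives an isomorphic bundle, through multiplication by $\sqrt{-1}$. Q.E.D.\bigskip

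Fix $q\in\{0,1,2\}$, and put $n=6+q$ and $Z=\bigcup_{j\leq q}Z_j$. Let $f$ be a large integer and
\[\ka=f^{-2}.\]
Let $P\to T^4\setminus\Sigma$ be the fibre product of the circle bundles of $N_a\otimes E_a^{\otimes2f}$, $a=1,2$, multiplied by $q$ circles with coordinates $y_j$. By Lemma 3.1, $G$ acts freely on $P$.

The metrics depend on a parameter $p=(\log L_1,\ldots,\log L_4,t_1,t_2,z_1,\ldots,z_q)$ in a small closed ball of $\R^n$, whose centre is specified below. Put
\[\ep_a=\ka e^{t_a},\qquad m_j=\ka^{1/2}e^{z_j}.\]
Give $T^4$ the metric $\sum L_i^2dx_i^2$, and let $r$ be the distance to $\Sigma\cup Z$. Choose invariant connections on $N_a$, smooth in $p$ and independent of $f$. We require them to be the standard ones on fixed tubes around $\Sigma$ (that is, $\pm\theta_0$ or trivial, according to Lemma 3.1) and to be flat near $Z$. The resulting connection forms $\theta_a$ on $P$ satisfy
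\[d\theta_a=16\pi f\,dx_a\wedge dx_{a+2}+\varphi_a,\]
where $\varphi_a$ is independent of $f$, and is $O(r^{-2})$ and coclosed near $\Sigma$. Define
\[e^i=L_idx_i,\quad e^{4+a}=\ep_a\theta_a,\quad e^{6+j}=m_jdy_j,\qquad \Pi_l=e^l\otimes e^l,\qquad g_P=\sum_{l=1}^n\Pi_l.\]
The $\Pi_l$ are $G$-invariant. We identify their span with $\R^n$, and single out the vectors
\[w_i=\sum_{k\leq4,\,k\neq i}\Pi_k-\Pi_{4+\bar\imath},\qquad b_a=\Pi_{4+a}-\Pi_a-\Pi_{a+2},\qquad v_j=\Pi_{6+j}-\frac12\sum_{k\leq4}\Pi_k.\]

Near a circle $\ell\subset\Sigma_i$, use radial parallel transport in $E_1$ and $E_2$. By Lemma 3.1 this identifies $P$ with an open set of $Q\times T_\ell$, where $T_\ell$ is a flat $(2+q)$-torus and $\si_i$ acts as $\si\times{\rm id}$. Put $g^0=|dx|^2+\ep_{\bar\imath}^2\theta_0^2+g_{T_\ell}$. Let $g^c$ be the product metric of $\A\times T_\ell$, with $\A$ scaled by $\ep_{\bar\imath}$.

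Near a point of $Z_j$, radial transport identifies $P$ with the product of a ball of $\R^4$, the circle of $y_j$ and a flat $(1+q)$-torus $T$. Let $g^0$ be the flat product metric. Let $g^c$ be the product metric of $\B\times T$, with $\B$ scaled by $m_j$. The involution $\iota$ extends freely to $\B\times T$.

In both cases the connections of $g_P$ and $g^0$ differ by $f$ times a $1$-form with linear coefficients, and $\ep_af$ is of order $\ka^{1/2}$. Together with (\ref{ah}) and (\ref{sch}), this gives
\begin{equation}\label{exp}
g_P=g^0+H'+O(\ka r^2),\qquad g^c=g^0+H+O(|H|^2).
\end{equation}
Here $H'=O(\ka^{1/2}r)$ has only mixed base--fibre components, which depend only on the base point, and
\[H=-\frac{2\ep_{\bar\imath}}r\,w_i\ \mbox{ near }\Sigma_i,\qquad H=-\frac{m_j^2}{r^2}\,v_j\ \mbox{ near }Z_j.\]
Each derivative costs at most a factor $r^{-1}$.

We now remove from $P/G$ small neighbourhoods of the fibres over $\Sigma\cup Z$. We glue in four cores $\A\times T_\ell$ and $q$ cores $(\B\times T)/\iota$, truncated at the corresponding radius. The result is a compact connected $n$-manifold $X=X_f$. Let $\zeta$ be a cutoff function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
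\[g=\zeta(r/r_0)\,g^c+(1-\zeta(r/r_0))\,g_P,\qquad r_0=\ka^{1/5},\qquad \E=\Ric(g)-\ka g.\]
The group $O(2)^q$ acts isometrically on $X$ through the $y_j$. {\it From now on all tensors on $X$ are invariant under $O(2)^q$.}

For different $p$, the identifications of the ends of $\A$ and $\B$ with $P$ differ by a smooth family of diffeomorphisms which commute with dilations and do not depend on $f$. We extend this family over $\A$ and $\B$ by cutting off the vector fields which generate it. In this way $X$ does not depend on $p$, and $g$ is smooth in $p$.

Let $\rho_0=\ka$ near $\Sigma$ and $\rho_0=\ka^{1/2}$ near $Z$. Let $\rho$ be a smooth weight comparable to $r+\rho_0$ there, where $r=0$ on the compact parts of the cores, and comparable to $1$ elsewhere. We take it so that $|D^j\rho|\lesssim\rho^{1-j}$. The sign $\lesssim$ hides constants independent of $f$ and $p$.

Write $\Av\,\phi$ for $\int_X\phi\,dv_g$ divided by the volume of $(P/G,g_P)$. Then $\Av\,\rho^{-b}\lesssim1$ for $b<3$. Let $k_l$ be $\Pi_l$ cut off to zero where $r\leq C\rho_0$, for a fixed large $C$. Finally, with $|L|=L_1L_2L_3L_4$, put
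\[A_i=\frac{32\pi e^{t_{\bar\imath}}L_i}{|L|},\qquad B_a=\frac{128\pi^2e^{2t_a}}{(L_aL_{a+2})^2},\qquad S_j=\frac{16\pi^2e^{2z_j}}{|L|},\]
\[\Psi(p)=\sum_iA_iw_i+\sum_aB_ab_a+\sum_jS_jv_j-\sum_l\Pi_l\ \in\R^n.\]

\begin{Le} The map $\Psi$ is a diffeomorphism of $\R^n$ onto an open set. It vanishes at the point $p_*$ where $A_i=2+q/2$, $B_a=5+q$ and $S_j=1$.\end{Le}

{\bf Proof.} Suppose that $\sum A_i'w_i+\sum B_a'b_a+\sum S_j'v_j=0$. The fibre components give $S_j'=0$ and $B_a'=A_a'+A_{a+2}'$. The base components then give $A_i'=A'_{i+2}$, $A_1'=2A_2'$ and $A_2'=2A_1'$. So the $w_i,b_a,v_j$ form a basis. Up to additive constants,
\begin{equation}\label{log}
\log A_i=-\langle w_i,p\rangle,\qquad\log B_a=2\langle b_a,p\rangle,\qquad\log S_j=2\langle v_j,p\rangle.
\end{equation}
Hence $p\mapsto(A,B,S)$ is a diffeomorphism onto the positive orthant, and $\Psi$ is an invertible affine function of $(A,B,S)$. The zero is checked by substitution. Q.E.D.

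We centre the ball of parameters at $p_*$.

\begin{Le} The following estimates hold, and remain true after one differentiation in $p$:
\begin{enumerate}
\item $|D^j{\rm Rm}|\lesssim\rho^{-2-j}$ and $|D^j\E|\lesssim\ka^{3/5}\rho^{-9/4-j}$;
\item $\Av\bigl(\rho^{-1/4}|\De_gk_l|\bigr)\lesssim\ka^{3/4}$;
\item $\Av\langle\E,k_l\rangle=\ka\Psi_l(p)+O(\ka^{11/10})$.
\end{enumerate}\end{Le}

{\bf Proof.} There are three regions.

{\it The region $r\leq r_0$.} Here $\E=-\ka g$, and the contribution to 3 is $O(\ka r_0^3)$.

{\it The region $r\geq2r_0$.} Put $F^a=\ep_ad\theta_a$. The frame dual to the $e^l$ has connection coefficients $O(|F|)$, and the curvature is $O(|F|^2+|DF|)$. The Ricci tensor has the components
\[\tfrac14\sum_{i,k}F^a_{ik}F^b_{ik}\ \mbox{ on the fibre},\qquad-\tfrac12\sum_{a,l}F^a_{il}F^a_{kl}\ \mbox{ on the base},\]
and mixed components $\pm\frac12\de F^a=O(\ka)$. The constant part of $F^a$ contributes exactly $\ka B_ab_a$. The other terms on the diagonal are $O(\ka^{3/2}r^{-2}+\ka^2r^{-4})=O(\ka^{11/10})$. So $\E=O(\ka)$, and the contribution to 3 is $\ka(\sum B_ab_a-\sum\Pi_l)+O(\ka^{11/10})$.

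{\it The annuli $r_0\leq r\leq2r_0$.} By (\ref{exp}),
\[g-g^0=\zeta H+(1-\zeta)H'+O(\ka^{6/5}),\]
and both main terms are $O(\ka^{3/5})$. The connection coefficients of $g^0$ are $O(\ka r_0^{-2})$, and its Ricci tensor is quadratic in them. Up to $O(\ka^{6/5}r_0^{-2})$, the tensor $\Ric(g)$ is therefore the flat linearized Ricci tensor of $\zeta H+(1-\zeta)H'$. This completes the proof of 1.

The term $(1-\zeta)H'$ produces only mixed components. Next, $\beta H=0$ for the flat metric, because $w_i$ and $v_j$ restrict on the normal space to half their trace. So $\beta(\zeta H)$ is supported in the annulus, and $\de^*\beta(\zeta H)$ integrates to zero. By (\ref{id}), the integral of the linearized Ricci tensor over a normal slice is
\[\frac12\int\De(\zeta H)=\frac12\int_{r=r_0}\partial_rH=\left\{\begin{array}{ll}4\pi\ep_{\bar\imath}\,w_i&\mbox{near }\Sigma_i,\\ 2\pi^2m_j^2\,v_j&\mbox{near }Z_j.\end{array}\right.\]
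There are eight circles of length $L_i$ in $\Sigma_i$ and eight points in $Z_j$. Dividing by $|L|$, we obtain $\ka A_iw_i$ and $\ka S_jv_j$. This proves 3.

For 2, the same expansions give $|\De_gk_l|\lesssim\ka\rho^{-d}+\ka^{1/2}\rho^{-1}$ for $r\leq2r_0$, where $d=3$ or $4$ is the codimension. Elsewhere $|\De_gk_l|\lesssim\ka\rho^{-3}$. Integration gives the bound.

Finally, $|D^j\partial_pg|\lesssim\rho^{-j}$, and the cores are Ricci-flat for every $p$. In all the expansions above, $p$ enters only through smooth bounded coefficients, the functions $r$ and $\zeta(r/r_0)$, and the frame. So differentiation in $p$ does not change the order of any term. Q.E.D.

\section{Einstein metrics of small diameter}

By Lemma 3.3, for a fixed small $c>0$ the metric $\rho(x)^{-2}g$ is uniformly controlled in normal coordinates on the ball of radius $c$ in $T_xX$. Let $|u|_{k,x}$ be the $C^{k,1/2}$ norm, in these coordinates, of the components of $u$ in a radially parallel $g$-orthonormal frame. Put
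\[\|u\|_2=\sup_x\rho(x)^{1/4}|u|_{2,x},\qquad\|u\|_0=\sup_x\rho(x)^{9/4}|u|_{0,x}.\]
The Schauder estimate $\|u\|_2\lesssim\|\De_gu\|_0+\sup\rho^{1/4}|u|$ holds uniformly. Fix a smooth $G$-invariant function $\psi\geq0$ on $T^4$, with mean $1$ and support disjoint from $\Sigma\cup Z$. Put $K_l=\psi\Pi_l$.

\begin{Le} For large $f$ we have:
\begin{enumerate}
\item for every symmetric $2$-tensor $v$ of class $C^{0,1/2}$, there is a unique pair $(u,c)$, $c\in\R^n$, with
\[\De_gu=v+\sum c_lK_l,\qquad\Av\langle u,K_l\rangle=0\quad(1\leq l\leq n),\]
and $\|u\|_2+|c|\lesssim\|v\|_0$;
\item $\|\om\|_2\lesssim\|\De_g\om\|_0$ for every $1$-form $\om$.
\end{enumerate}\end{Le}

{\bf Proof.} The problem in 1 has index zero, so it is enough to prove the estimate. If it fails, there is a sequence with $f\to\infty$, $p$ convergent, $\|v\|_0\to0$ and $\sup\rho^{1/4}|u|+|c|=1$. Then $\|u\|_2$ is bounded. We pass to subsequences freely.

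{\it The limit on $T^4$.} Over a compact subset of $T^4\setminus(\Sigma\cup Z)$, the components of $u$ in the coframe $(e^l)$ have bounded gradient, and the fibres shrink to points. So these components converge uniformly to functions on the base. The connection coefficients and the curvature tend to zero. Testing against functions on the base, we find that the limit satisfies $\De u_\infty=\psi\sum c_l\Pi_l$ componentwise.

Since $|u_\infty|\lesssim r^{-1/4}$ and the codimension is at least $3$, this equation holds on all of $T^4$. Integrating gives $c=0$, so $u_\infty$ is constant. The group generated by $G$ and the reflections $y_j\mapsto-y_j$ acts on the $e^l$ by $n$ distinct nontrivial characters. Hence $u_\infty$ is a combination of the $\Pi_l$, and it vanishes by the orthogonality conditions.

The supremum of $\rho^{1/4}|u|$ therefore tends to $1$, and is attained at points $x$ with $\rho(x)\to0$. Rescale the metric by $\rho(x)^{-2}$, and multiply the components of $u$ by $\rho(x)^{1/4}$. We obtain a nonzero limit, in one of three situations.

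{\it The case $\rho(x)/\rho_0\to\infty$.} The fibres again shrink. The limit has harmonic components on $(\R^3\setminus\{0\})\times\R$ or on $\R^4\setminus\{0\}$, bounded by $Cr^{-1/4}$. These extend to bounded harmonic functions on $\R^4$ which tend to $0$ as $r\to\infty$. So they vanish.

{\it The case $\rho(x)\lesssim\rho_0$, near $\Sigma$.} On the universal cover of $T_\ell$ we obtain a solution on $\A\times\R^{2+q}$. It vanishes by Lemma 2.1.

{\it The case $\rho(x)\lesssim\rho_0$, near $Z$.} We obtain a solution on $\B\times\R^{1+q}$. It is constant along the flat factor, because $\ep_a/\rho_0\to0$ and because of the invariance in the $y_j$. Its components which are functions or $1$-forms on $\B$ vanish by the maximum principle. The remaining component is invariant under $O(2)$ and $\iota$, and vanishes by Lemma 2.2.

Each case is contradictory, and 1 follows. The proof of 2 is the same, since no nonzero constant $1$-form is invariant. Q.E.D.

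\begin{Th} Let $n\in\{6,7,8\}$ or $n\geq18$. There is a sequence of compact simply connected Riemannian $n$-manifolds $(M_f,g_f)$ such that
\[\Ric(g_f)=(n-1)g_f,\qquad{\rm diam}(M_f,g_f)\leq C/f,\qquad\lambda_1(M_f,g_f)\geq f^2/C.\]
\end{Th}

{\bf Proof.} Let first $n=6+q$. For $\hat g=g+h$ we solve
\begin{equation}\label{main}
\Ric(\hat g)-\ka\hat g+\tfrac12\de^*_{\hat g}\beta_gh=\sum c_lK_l,\qquad\Av\langle h,K_l\rangle=0.
\end{equation}
By (\ref{id}), the left side of the first equation is $\E+\frac12\De_gh-\ka h+{\cal N}(h)$. The remainder ${\cal N}(h)$ is a sum of terms $h*D^2h$, $Dh*Dh$ and ${\rm Rm}*h*h$, with coefficients smooth in $h$. Since $\rho\gtrsim\ka$, we have, as long as $\ka^{-1/4}(\|h\|_2+\|h'\|_2)$ is small,
\[\|{\cal N}(h)-{\cal N}(h')\|_0\lesssim\ka^{-1/4}(\|h\|_2+\|h'\|_2)\,\|h-h'\|_2.\]
Also $\|\ka h\|_0\lesssim\ka\|h\|_2$ and $\|\E\|_0\lesssim\ka^{3/5}$. Lemma 4.1 and the contraction principle give a solution $(h,c)$, differentiable in $p$, with
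\begin{equation}\label{size}
\|h\|_2+\|\partial_ph\|_2\lesssim\ka^{3/5}.
\end{equation}
The bound on $\partial_ph$ follows by differentiating (\ref{main}) and applying Lemma 4.1 again. In particular $|h|_{2,x}\lesssim\ka^{7/20}$ everywhere. So (\ref{main}) is elliptic and $h$ is smooth.

Next we remove the coefficients $c_l$. Take the mean of (\ref{main}) against $k_l$. For large $f$ we have $\Av\langle K_j,k_l\rangle=\de_{jl}$, whence
\[c_l=\Av\langle\E,k_l\rangle+\tfrac12\Av\langle h,\De_gk_l\rangle-\ka\Av\langle h,k_l\rangle+\Av\langle{\cal N}(h),k_l\rangle.\]
By Lemma 3.3 and (\ref{size}), the second term is $O(\ka^{27/20})$ and the third is $O(\ka^{8/5})$. The last is $O(\ka^{6/5})$, because $|{\cal N}(h)|\lesssim\ka^{6/5}\rho^{-5/2}$. The same bounds hold for the derivatives in $p$. Therefore
\begin{equation}\label{bal}
\ka^{-1}c=\Psi+O(\ka^{1/10})\quad\mbox{in }C^1.
\end{equation}
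By Lemma 3.2 and degree theory, $c$ vanishes at some point $p_f$, and $p_f\to p_*$.

Take $p=p_f$ and put $\om=\beta_gh$. Applying $\beta_{\hat g}$ to (\ref{main}) and using (\ref{id}), we get
\[\De_{\hat g}\om=2\Ric_{\hat g}(\om),\qquad\Ric_{\hat g}=\ka\hat g-\tfrac12\de^*_{\hat g}\om.\]
By (\ref{size}), this gives $\|\De_g\om\|_0\lesssim\ka^{7/20}\|\om\|_2$. Lemma 4.1 then forces $\om=0$. Thus $\Ric(\hat g)=\ka\hat g$.

The diameter of $(X,\hat g)$ is bounded independently of $f$. Hence $\frac{\ka}{n-1}\hat g$ has Einstein constant $n-1$ and diameter $O(1/f)$.

It remains to bound the order of $\pi_1(X)$, which is finite by Myers' theorem. The boundary of each core carries its fundamental group, so $\pi_1(X)$ is generated by loops in $P/G$. The fibres of $P$ generate an abelian normal subgroup. The circles $y_j$ bound discs in the cores $\B$. The two other circles have order at most $2$, since $\pi_1(\A)=\Z_2$. So this subgroup has order at most $4$. The quotient by it is the orbifold fundamental group of $T^4/G$, divided by relations coming from the four cores $\A$, and does not depend on $f$. Thus $|\pi_1(X)|$ is bounded, and the universal cover $M_f$ of $X$ also has diameter $O(1/f)$.

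Every $n\geq18$ is a sum of integers equal to $6$, $7$ or $8$. For such $n$ we take products and rescale. The bound on $\lambda_1$ follows from [19]. Q.E.D.

\begin{rem} Products also give $12\leq n\leq16$. We obtain nothing for $n=4,5,9,10,11,17$. The case $n=7$ is that of the Freund--Rubin solutions $AdS_4\times M^7$ of eleven-dimensional supergravity.\end{rem}

\section{Eigenvalues and eigentensors of $\De_X$ acting on $\s^2(X)$}

In this section $q=0$, so that $X=X_f$ has dimension six and no invariance is imposed on tensors. We write $\De_X$ for the Lichnerowicz Laplacian of the Einstein metric $\ka\hat g/5$, which has $\Ric=5g$. A vector of $\R^6$ stands for the corresponding combination of the $\Pi_l$.

\begin{center}{\bf Table I}\\[6pt]
\begin{tabular}{|c|c|c|}\hline
Limiting eigenvalue&Limiting eigentensors&Multiplicity\\ \hline
$-20$&$(1,-1,1,-1,2,-2)$&1\\ \hline
&$(1,1,1,1,1,1)$&\\
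$0$&$(1,0,-1,0,0,0)$&3\\
&$(0,1,0,-1,0,0)$&\\ \hline
$60$&$(1,1,1,1,-2,-2)$&1\\ \hline
$160$&$(1,-1,1,-1,-1,1)$&1\\ \hline
\end{tabular}\end{center}

\begin{Th} There is $c>0$ such that, for large $f$:
\begin{enumerate}
\item the nonzero eigenvalues of $\De_X$ on functions, and all its eigenvalues on $1$-forms, are at least $cf^2$;
\item on $\s^2(X)$, all the eigenvalues except the first six are at least $cf^2$.
\end{enumerate}
As $f\to\infty$, the first six eigenvalues on $\s^2(X)$ and their eigentensors converge to those of Table I.
\end{Th}

{\bf Proof.} We work with $\hat g$, whose eigenvalues are $\ka/5$ times those of $\De_X$. By (\ref{size}), Lemma 4.1 holds for $\De_{\hat g}$, and the limits in its proof are unchanged. Assertion 1 follows from the diameter bound and from part 2 of that lemma.

Consider a sequence of eigentensors $u$ with eigenvalues $\mu$, where $f\to\infty$ and $\limsup\mu\leq0$. Normalize them so that $\rho^{1/4}|u|$ has maximum $1$, attained at $x$. Kato's inequality at $x$ gives $\mu\rho(x)^2\geq-C$. We can therefore take limits as in Lemma 4.1, and we obtain an equation $\De u_\infty=\mu_\infty u_\infty$ with $\mu_\infty\leq0$.

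The limits with $\rho(x)\to0$ vanish, by the maximum principle or by Lemma 2.1. So the limit on $T^4$ is nonzero. It follows that $\mu\to0$ and that $u_\infty$ is a constant vector of $\R^6$. As $|u|\leq\rho^{-1/4}$, the convergence holds in mean square. By orthogonality there are at most six independent such sequences, and this proves 2.

On the other hand, $\Av\langle\De_{\hat g}k_j,k_l\rangle\to0$ by Lemma 3.3 and (\ref{size}). By the min-max principle, the first six eigenvalues satisfy $\limsup\mu\leq0$. So they tend to $0$, and along subsequences their eigentensors converge to an orthogonal basis of $\R^6$. Let $u$ be one of these eigentensors. Since $\De_{\hat g}$ commutes with $\de$, assertion 1 gives $\de u=0$.

Differentiate (\ref{main}) at $p_f$ in a direction $v\in\R^6$, and write $\gamma$ for the derivative of $\hat g$. Both $c$ and $\om$ vanish at $p_f$, so for some $1$-form $\eta$
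\[\tfrac12\De_{\hat g}\gamma-\ka\gamma+\de^*\eta=\sum_l(\partial_vc_l)K_l.\]
The tensor $\gamma$ is bounded, and tends to $2v$ away from the cores. Pairing with $u$ and using (\ref{bal}), we get
\[(\mu/\ka-2)\bigl(\langle v,u_\infty\rangle+o(1)\bigr)=\langle d\Psi_{p_*}(v),u_\infty\rangle+o(1).\]
By (\ref{log}) and Lemma 3.2,
\[d\Psi_{p_*}=-2\sum_{i=1}^4w_i\otimes w_i+10\sum_{a=1}^2b_a\otimes b_a,\]
which is symmetric. The choice $v=u_\infty$ shows that $\mu/\ka$ converges. The other choices show that $u_\infty$ is an eigenvector of $d\Psi_{p_*}$ with eigenvalue $\lim\mu/\ka-2$.

The vectors in the four rows of Table I are eigenvectors of this matrix, with eigenvalues $-6$, $-2$, $10$ and $30$. Adding $2$ and multiplying by $5$ gives the first column. Q.E.D.

\begin{rem} The negative eigenvalue shows that these six-dimensional metrics are unstable. Our results do not decide whether the diameter is bounded below among stable Einstein metrics, or among those with a Killing spinor.\end{rem}

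\bigskip{\bf References}\bigskip

[1] {\bf M. T. Anderson,} Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem, Duke Math. J. {\bf 68} (1992), 67--82.

[2] {\bf M. Atiyah and N. Hitchin,} The geometry and dynamics of magnetic monopoles, Princeton University Press (1988).

[3] {\bf A. Besse,} Einstein manifolds, Springer-Verlag (1987).

[4] {\bf M. Boucetta,} Spectra and symmetric eigentensors of the Lichnerowicz Laplacian on $S^n$, arXiv preprint (2007).

[5] {\bf S.-Y. Cheng,} Eigenvalue comparison theorems and its geometric applications, Math. Z. {\bf 143} (1975), 289--297.

[6] {\bf A. C.-P. Chu and D. Stern,} A variational construction for Einstein metrics on connected sums of $S^2\times S^2$, arXiv:2610.29882.

[7] {\bf T. C. Collins, D. Jafferis, C. Vafa, K. Xu and S.-T. Yau,} On upper bounds in dimension gaps of CFTs, arXiv:2201.03660.

[8] {\bf N. Cribiori, D. Junghans, V. Van Hemelryck, T. Van Riet and T. Wrase,} Scale-separated $AdS_4$ vacua of IIA orientifolds and M-theory lifts, Phys. Rev. D {\bf 104} (2021), 126014.

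[9] {\bf O. DeWolfe, A. Giryavets, S. Kachru and W. Taylor,} Type IIA moduli stabilization, J. High Energy Phys. {\bf 07} (2005), 066.

[10] {\bf L. Foscolo,} ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface, J. Diff. Geom. {\bf 112} (2019), 79--120.

[11] {\bf S. J. Greenwald,} Diameters of spherical Alexandrov spaces and curvature one orbifolds, Indiana Univ. Math. J. {\bf 49} (2000), 1449--1479.

[12] {\bf T. Hausel, E. Hunsicker and R. Mazzeo,} Hodge cohomology of gravitational instantons, Duke Math. J. {\bf 122} (2004), 485--548.

[13] {\bf N. Hitchin,} $L^2$-cohomology of hyperk\"ahler quotients, Comm. Math. Phys. {\bf 211} (2000), 153--165.

[14] {\bf D. Joyce,} Compact Riemannian 7-manifolds with holonomy $G_2$, I, J. Diff. Geom. {\bf 43} (1996), 291--328.

[15] {\bf H. Kodama and A. Ishibashi,} A master equation for gravitational perturbations of maximally symmetric black holes in higher dimensions, Prog. Theor. Phys. {\bf 110} (2003), 701--722.

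[16] {\bf T. Ozuch,} Positive Einstein metrics on infinitely many four-manifolds, arXiv:2610.08052.

[17] {\bf W. Seaman,} Harmonic two-forms in four dimensions, Proc. Amer. Math. Soc. {\bf 112} (1991), 545--548.

[18] {\bf A. Sen,} A note on enhanced gauge symmetries in M- and string theory, J. High Energy Phys. {\bf 09} (1997), 001.

[19] {\bf J. Q. Zhong and H. C. Yang,} On the estimate of the first eigenvalue of a compact Riemannian manifold, Sci. Sinica Ser. A {\bf 27} (1984), 1265--1273.

\end{document}
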